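\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sn}{\mathsf n}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Eff}{\Lambda_{\rm eff}(X)}

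\title[Height zeta functions of solvable groups]{Height zeta functions of solvable groups: analytic continuation and error terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count rational points of bounded height, with a power-saving error term, on smooth projective varieties with a dense orbit of a split solvable group. The number field and the big line bundle are arbitrary. We assume that stabilizers are connected, and that either the unipotent radical is commutative or each boundary component is geometrically irreducible and has a dense orbit.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a number field $F$, a smooth projective variety $X$ over $F$, and an open subset $U\subset X$. An adelically metrized big line bundle $\mathcal L=(L,\|\cdot\|)$ defines a height $\sH_{\mathcal L}$ and a counting function
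$$
\mathsf N(U,\mathcal L,\sB):=\#\{x\in U(F)\mid \sH_{\mathcal L}(x)\le \sB\}.
$$
Let $a(L)$ be the least $t$ such that $tL+K_X$ lies in the pseudo-effective cone $\Eff$, and let $b(L)$ be the codimension of the smallest face containing $a(L)L+K_X$. The conjectures of \cite{FMT,BM} predict growth of order $\sB^{a(L)}\log(\sB)^{b(L)-1}$. For $L=-K_X$, the constant was proposed by Peyre \cite{Pe}.

When $U$ is a group, harmonic analysis often yields an analytic continuation of the height zeta function, and with it the lower order terms and a power saving; see \cite{BT,CT1,CT2,ST}. For one-sided actions of noncommutative solvable groups, the closest earlier results are these:
\begin{itemize}
\item Tanimoto and Tschinkel \cite[Theorem 5.1]{TT} obtained the continuation for the $ax+b$ group over $\mathbb Q$, under three conditions on the divisors of the coordinate functions.
\item Wang \cite{Wa} proved Manin's conjecture for all strictly split compactifications of that group over $\mathbb Q$. He saves one logarithm in a smoothed count and leaves the secondary terms as an open problem.
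\item Takloo-Bighash, Tanimoto, and Tschinkel \cite[Theorem 1]{TTT} found the leading anticanonical term for all connected solvable groups, assuming normal crossings unless the group is a torus or unipotent. Their theorem gives no error term.
\end{itemize}

We allow all adelic metrics which are locally constant at finite places and H\"older continuous at infinity.

\begin{theo}\label{theo:main}
Let $G$ be a split connected solvable linear algebraic group over $F$. Let $G$ act on a smooth projective variety $X$ of positive dimension, with a dense orbit $U$ whose stabilizers are connected. Assume one of the following:
\begin{itemize}
\item[(A)] the unipotent radical of $G$ is commutative;
\item[(B)] each component of $X\setminus U$ is geometrically irreducible and has a dense orbit.
\end{itemize}
Then for every big $\mathcal L$ there are $\delta>0$ and a polynomial $P$ of degree $b(L)-1$ with
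$$
\mathsf N(U,\mathcal L,\sB)=\sB^{a(L)}P(\log \sB)+O(\sB^{a(L)-\delta}).
$$
For $L=-K_X$, the leading coefficient of $P$ is Peyre's constant.
\end{theo}

This follows from a continuation in all variables, of the kind asked for in \cite[Section 2]{TT}. Let $w_1,\dots,w_k$ generate the extremal rays of the dual $\Lambda^*$ of $\Eff$, and let $\sZ$ be the height zeta function of $U$ on $\Pic(X)_{\mathbb C}$.

\begin{theo}\label{theo:zeta}
Under the same assumptions, $\sZ(z-K_X)\prod_i\langle z,w_i\rangle$ extends holomorphically to the tube over a neighborhood of $\Eff$, with polynomial growth in vertical strips.
\end{theo}

Case (A) imposes no condition on the boundary: it need not have normal crossings, and Galois may permute its geometric components. It covers every smooth equivariant compactification of every $\G_a^n\rtimes\G_m^r$, so it removes all the conditions of \cite{TT} and solves Wang's problem. Case (B) allows any unipotent radical. Since a Borel subgroup has finitely many orbits on a spherical variety \cite{Br}, it covers smooth projective spherical varieties of split reductive groups, provided that the Borel subgroup has connected generic stabilizer and its invariant prime divisors are geometrically irreducible.

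We do not compute $\delta$. We also do not treat nonsplit tori, disconnected stabilizers, or a noncommutative radical together with an arbitrary boundary.

Like \cite{TTT}, which follows Peyre \cite{Pe2}, we count in translated boxes of heights and isolate the transverse contacts with the boundary. We then show that certain derivatives of the smoothed count decay exponentially, so that the secondary terms never have to be identified. In case (A) we use reciprocity and Weyl's inequality, as in \cite{Wa}, together with a rigidity property of roots of polynomial congruences on cubes. In case (B) we cover the range of summation by lines whose resultants have only small prime factors. On these lines we use a nilpotent version of the $q$-van der Corput method of Heath-Brown \cite{HB}.

\section{Geometry}

Write $G=N\rtimes T$, acting on the right. A homogeneous space of a split solvable group is, over $F$, a product of an affine space and a split torus \cite[Theorem 5]{Ro}. Thus $U$ is affine, $X$ is rational, and $D=X\setminus U$ is a divisor. Let $D_\iota$, $\iota\in\cI$, be its components, and let $F_\iota$ be the algebraic closure of $F$ in $F(D_\iota)$.

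We fix dense open subsets $D_\iota^\circ\subset D_\iota$ in the smooth locus of $D$; they are geometrically integral over $F_\iota$. In case (A), let $D^\circ_\iota$ be the trace of $D$ on an affine chart of $X_{F_\iota}$ with \'etale coordinates $(t,z)$, in which $D$ is given by $t=0$. In case (B), we choose $D_\iota^\circ$ to be a split torus inside the dense orbit of $D_\iota$. Nothing else about (B) will be used.

The stabilizer of a point of $U(F)$ projects onto a subtorus of $T$. Replacing $T$ by a complement, we may assume that the stabilizer is a subgroup $W\subset N$. Fix a polynomial section of $N\to W\backslash N$, and write points of $U=(W\backslash N)\times T$ as $g=na$. Let $-\kappa\in\Z^{\cI}$ be the divisor of an invariant top degree form. Define cocharacters $\lambda_\iota$ of $T$ by $\langle\chi,\lambda_\iota\rangle=\ord_{D_\iota}\chi(a)$, and put $\lambda(u)=\sum u_\iota\lambda_\iota$ for $u\in\R^{\cI}$.

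\begin{prop}\label{prop:geom}
\begin{enumerate}
\item The sequence $0\to\mathfrak X^*(T)\to\Z^{\cI}\to\Pic(X)\to0$ is exact, as is its analog over $\bar F$, and $\lambda(\Z^{\cI})=\mathfrak X_*(T)$.
\item The $D_\iota$ generate $\Eff$. The cone $\Lambda^*=\ker\lambda\cap\R^{\cI}_{\ge0}$ contains a vector with positive coordinates.
\item The class $-K_X$ is big.
\item If $\eta\colon N\to\G_a$ is a nonzero homomorphism vanishing on $W$, $c\in F$, and $\chi\in\mathfrak X^*(T)$, then $\ord_{D_\iota}(\eta-c)<\langle\chi,\lambda_\iota\rangle$ for some $\iota$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\Pic(U)=0$, units on $U$ are multiples of characters, and $\Pic(X)$ is torsion-free. This gives (1). Every nonempty complete linear system has an invariant member, by Borel's fixed point theorem. This gives (2), where the degrees of the $D_\iota$ provide the positive vector. The vector fields of the action are tangent to $D$, so a nonzero wedge product of them is an anticanonical section vanishing on $D$; hence (3). If (4) failed, $(\eta-c)/\chi(a)$ would be a nonconstant regular function on $X$.
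\end{proof}

\section{Height zeta functions}

Put $\sn=[F:\mathbb Q]$, let $\fo$ be the ring of integers of $F$, and let $\A$ be its ring of adeles.

\medskip
\noindent{\em Step 1.} Metrize a basis of $\Pic(X)$ and extend by linearity. After a correction which is linear in the class, we may assume that the given $\mathcal L$ belongs to this system. For $g\in U(F_v)$, let $\bh_v(g)\in\R^{\cI}$ be the vector of negative logarithms of the norms of the canonical sections of the $\mathcal O(D_\iota)$. Put
$$
\bh=\sum_v\bh_v,\qquad \sH(\mathbf s,g)=e^{\langle\mathbf s,\bh(g)\rangle},\qquad \sZ(\mathbf s)=\sum_{g\in U(F)}\sH(\mathbf s,g)^{-1}.
$$
Then $\lambda(\bh(na))=-\log|a|_{\A}$, and the coordinates of $\bh$ are bounded below. Hence $\bh(U(F))$ lies in a translate of $\Lambda^*$ inside $\ker\lambda$.

The canonical sections are invariant for suitable linearizations. Therefore $\bh$ is invariant under a compact open subgroup of $G(\A_{\rm fin})$, and $\bh(gy)-\bh(g)$ is bounded for $y$ in a compact subset of $G(\A)$. For $y\in G(F_\infty)$ within $1/R$ of the identity, this difference is $O(R^{-c})$, for some $c>0$.

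\medskip
\noindent{\em Step 2.} For $u\in\ker\lambda$ and smooth $\phi$ supported in a fixed ball of $\R^{\cI}$, put
$$
E_\phi(u)=\sum_{g\in U(F)}\sH(\kappa,g)^{-1}\phi(\bh(g)-u).
$$
Normalize the measure on $\ker\lambda$ by the dual Picard lattice, and let $\tau(X)$ be Peyre's Tamagawa number.

\begin{prop}\label{prop:E}
\begin{enumerate}
\item We have $E_\phi(u)\ll\|\phi\|_\infty$. If $\phi\ge0$ equals $1$ on a sufficiently large ball, then $E_\phi\gg1$ on a translate of $\Lambda^*$.
\item There is a $\delta>0$ with $E_{\partial_{w_1}\cdots\partial_{w_k}\phi}(u)\ll\|\phi\|_{C^{k+1}}e^{-\delta|u|}$.
\item If $u\to\infty$ along an interior ray of $\Lambda^*$, then $E_\phi(u)\to\tau(X)\int_{\ker\lambda}\phi$.
\end{enumerate}
\end{prop}

\noindent{\em Step 3.} We deduce the theorems from this proposition, whose proof occupies the rest of the paper. For $\Re(z)$ in the interior of $\Eff$,
\begin{equation}\label{eq:laplace}
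\int_{\ker\lambda}E_\phi(u)e^{-\langle z,u\rangle}du=\sZ(\kappa+z)\int_{\ker\lambda}\phi(y)e^{\langle z,y\rangle}dy.
\end{equation}
Take $\phi=\partial_{w_1}\cdots\partial_{w_k}(\phi_0e^{-\langle z,\cdot\rangle})$, where $\int_{\ker\lambda}\phi_0=1$. The right side becomes $\pm\sZ(\kappa+z)\prod\langle z,w_i\rangle$. By (2), the left side is holomorphic, with polynomial growth, when all $\Re(z_\iota)>-\delta'$, for some $\delta'>0$. This proves Theorem~\ref{theo:zeta}.

Since $\langle L,w_i\rangle>0$, the function $\sZ(sL)$ continues with polynomial growth to a half-plane $\Re(s)>a(L)-\delta''$, and its only possible pole is $a(L)$. Put $\cX_X(z)=\int_{\Lambda^*}e^{-\langle z,u\rangle}du$. By (1) and \eqref{eq:laplace}, as $s$ decreases to $a(L)$,
$$
\sZ(sL)\asymp\cX_X(sL+K_X)\asymp(s-a(L))^{-b(L)}.
$$
So the pole has order $b(L)$. The Tauberian theorem of \cite[Appendix A]{CT1} turns such a continuation into the asymptotic formula of Theorem~\ref{theo:main}. Finally, (3) and dominated convergence give
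$$
\lim_{s\to1}(s-1)^{\operatorname{rk}\Pic(X)}\sZ(s\kappa)=\cX_X(-K_X)\tau(X).
$$
This is Peyre's prediction, because the rational variety $X$ satisfies weak approximation and $\mathrm H^1(F,\Pic(X_{\bar F}))=0$.

\section{Harmonic analysis}\label{sect:harm}

Fix a finite set $S$ of places, containing the infinite ones, such that $\fo_S$ is principal and all fixed objects in this paper have good reduction outside $S$. Write $[N]=N(F)\backslash N(\A)$. We use Tamagawa measures on $N$, $W$, and $T$, factored so that integral points have volume one for $v\notin S$. Let $\tau=\prod\tau_v$ be the measure $\sH(\kappa,\cdot)^{-1}dn\,da$ on $U(\A)$.

Let $\fp$ be a prime of $F_\iota$ of degree one over $v\notin S$. Let $\Omega_\fp\subset U(F_v)$ be the set of points which reduce into the fiber of $D_\iota^\circ$ at $\fp$ and meet $D$ with multiplicity one. On this set, $\ord_v(a)=\lambda_\iota$ and $\bh_v$ is $\log q_v$ times the $\iota$-th basis vector. Let $\Omega'_v$ be the complement of $U(\fo_v)$ and of all the $\Omega_\fp$. For $v\in S$, put $\Omega_v'=U(F_v)$.

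\begin{lemm}\label{lemm:local}
We have $\tau_v(\Omega_\fp)=q_v^{-1}(1+O(q_v^{-1/2}))$. For small $c>0$, the integral $\int_{\Omega_v'}e^{c|\bh_v|}d\tau_v$ is finite, and it is $O(q_v^{-3/2})$ for $v\notin S$.
\end{lemm}

\begin{proof}
For $v\notin S$, the measure $\tau_v$ is $(1-q_v^{-1})^{-\dim T}$ times the canonical measure on $X(\fo_v)$. The Lang--Weil estimates give the first claim and $\tau_v(\Omega'_v)\ll q_v^{-2}$. Computing on a log resolution of $(X,D)$, we see that $\int e^{4c|\bh_v|}d\tau_v$ is bounded uniformly in $v$, for small $c$. Now apply H\"older's inequality.
\end{proof}

A point $g\in U(\A)$ determines the set $\Sigma_0$ of places with $g_v\in\Omega_v'$. It also determines ideals $\fM_\iota$ of $F_\iota$, the products of the $\fp$ with $g_v\in\Omega_\fp$. Their relative norms are squarefree and pairwise coprime. Put $\varpi(\fM)=\prod_{\fp\mid\fM}\tau_v(\Omega_\fp)$. The sum of $\varpi(\fM_\iota)$ over a dyadic range of norms is bounded. Hence
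\begin{equation}\label{eq:tail}
\int_{|\bh-u|\le C}\exp\Big(c\sum_{v\in\Sigma_0}|\bh_v|\Big)d\tau\ll_C1.
\end{equation}

\begin{lemm}\label{lemm:vol}
Let $\chi$ be a character of the compact group $T(\A)/T(F)\R_{>0}^{\dim T}$, unramified outside $S$. As $\min u_\iota\to\infty$, the integral $\int\phi(\bh-u)\chi(a)d\tau$ tends to $\tau(X)\int_{\R^{\cI}}\phi$ if $\chi=1$, and to $0$ otherwise.
\end{lemm}

\begin{proof}
Put $\chi_\iota=\chi\circ\lambda_\iota\circ\Nm_{F_\iota/F}$. By Lemma~\ref{lemm:local}, the Laplace transform of $\bh_*(\chi\tau)$ is $\Xi(z)\prod\mathsf L(1+z_\iota,\chi_\iota)$, where $\Xi$ is the transform of a finite measure. Each $\mathsf L$-factor is the transform of a measure which is bounded on unit intervals, and whose translates tend to the residue times Lebesgue measure. By dominated convergence, the limit is $\Xi(0)\prod\operatorname{Res}_{s=1}\mathsf L(s,\chi_\iota)\int\phi$. For $\chi=1$ the constant is $\tau(X)$, because $\mathsf L(s,\Pic(X_{\bar F}))=\zeta_F(s)^{-\dim T}\prod\zeta_{F_\iota}(s)$.

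Suppose that all $\chi_\iota$ are trivial. For $v\notin S$ and $a\in T(F_v)\subset U(F_v)$, we have $\ord_v(a)=\sum n_\iota\lambda_\iota$, where $n_\iota$ is the intersection multiplicity with $D_\iota$. The geometric components of $D_\iota$ are Cartier, so $n_\iota$ is the order of a norm from $F_\iota\otimes F_v$. Thus $\chi_v=1$ for all $v\notin S$, and $\chi=1$.
\end{proof}

Let $\rho_N$ and $\rho_T$ be compactly supported probability densities on $N(\A)$ and $T(\A)$, and put $\Phi(y)=\sum_{\nu\in N(F)}\rho_N(\nu y)$. Replace $g$ by $gyb$ in each term of $E_\phi(u)$, and integrate against $\rho_N(y)\rho_T(b)$. Unfolding and the product formula give
$$
I(\phi,\Phi):=\sum_{\alpha\in T(F)}\int_{U(\A)}\phi(\bh(na)-u)\,\rho_T(\alpha^{-1}a)\int_{[W]}\Phi(\alpha^{-1}xn\alpha)\,dx\,d\tau.
$$
At finite places, we take normalized indicator functions of fixed subgroups preserving $\bh$, maximal outside $S$. At infinity, we take bump functions of radius $1/R$.

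\begin{proof}[Proof of Proposition~\ref{prop:E}(1)]
Take $R=1$ and a bump function $\phi_1$ wider than $\phi$. Then $E_\phi\ll\|\phi\|_\infty I(\phi_1,\Phi)\ll\|\phi\|_\infty$, by \eqref{eq:tail}. Lemma~\ref{lemm:vol} gives, as $\min u_\iota\to\infty$,
\begin{equation}\label{eq:main}
I(\phi,1)\to\tau(X)\int_{\R^{\cI}}\phi(y)\bar\rho(-\lambda(y))\,dy,
\end{equation}
where $\bar\rho$ is the push-forward of $\rho_T$ under $\log|\cdot|_{\A}$. If instead $\rho_N$ is the indicator function of a bounded fundamental domain, then $\Phi=1$. This gives $I(\phi,1)\ll E_{\phi_1}$, and the lower bound follows.
\end{proof}

The upper bound and H\"older continuity now imply
\begin{equation}\label{eq:smooth}
E_\phi(u)=I(\phi,\Phi)+O(R^{-c}\|\phi\|_{C^1}).
\end{equation}

From now on we work along sequences of data with a parameter $M\to\infty$. A quantity is {\em moderate} if its absolute value is at most $M^{o(1)}$, {\em significant} if it is at least $M^{-o(1)}$, and {\em negligible} if it is $O(M^{-c})$ for a fixed $c>0$. A quantity which is not negligible is significant along a subsequence; we pass to subsequences freely. Uniformity in auxiliary choices follows by making the worst choice in each term of the sequence.

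A function is {\em tame} if it is invariant under a congruence subgroup of moderate level, and its invariant derivatives at infinity of each fixed order $\ge0$ are moderate. Its Fourier expansion can be truncated at moderate frequencies, with an error smaller than any given significant quantity. We will often use the divisor bound: a nonzero integer of size $M^{O(1)}$ in a fixed number field has a moderate number of ideal divisors.

Put $M=e^{|u|}$, assume that $u/|u|\to\bar u\in\Lambda^*$, and let $J\subset\cI$ be the support of $\bar u$. Suppose that $R$ is moderate, $\phi$ is tame, and $I(\phi,\Phi)$ is significant; we also allow $\Phi-1$ in place of $\Phi$. By \eqref{eq:tail}, we may restrict $\exp\sum_{\Sigma_0}|\bh_v|$ to be moderate. Let $\Sigma$ be the union of $\Sigma_0$ and the primes below the $\fM_\iota$, $\iota\notin J$. The pairs $(\Sigma,g_\Sigma)$ have moderate total measure. So we may fix one for which the integral over the other places is significant. The product of the $q_v$ and of the sizes of $n_v$ and $a_v^{\pm1}$, over $v\in\Sigma$, is moderate.

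Fix a smooth $\vartheta\ge0$ on $F_S^\times$ with $\sum_{\epsilon\in\fo_S^\times}\vartheta(\epsilon y)=1$. We take it to be invariant under the diagonal $\R_{>0}$, with support compact modulo $\R_{>0}$ and integral at the finite places. For $j\in J$, sum over generators $m_j$ of $\Nm_{F_j/F}\fM_j\cdot\fo_S$, with weight $\vartheta(m_j)$. The $m_j$ which occur are {\em in range}, by which we mean:
\begin{itemize}
\item $m_j\in\fo$, and all its conjugates have size $\asymp M_j$, where $\log M_j\asymp\log M$;
\item $\ord_vm_j$ is bounded for finite $v\in S$, and is zero for $v\in\Sigma\setminus S$.
\end{itemize}
Coprimality of such elements, and their prime divisors, refer to places outside $S$. Put $\lambda(m)=\prod\lambda_j(m_j)\in T(F)$. Since $u\in\ker\lambda$,
\begin{equation}\label{eq:balance}
\prod_{j\in J} M_j^{\langle\chi,\lambda_j\rangle}\ \text{ is moderate for every }\chi\in\mathfrak X^*(T).
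\end{equation}
The $\alpha$ which contribute are thus $\alpha_0\lambda(m)$, where $\alpha_0\in T(\fo_\Sigma)$ has moderate height. Fixing $\alpha_0$, we arrive at a significant sum
\begin{equation}\label{eq:S}
\cS(B)=\sum_{(\fM,m)}\varpi(\fM)\,\E\,B\big(m,\lambda(m)^{-1}xn\lambda(m)\big).
\end{equation}
Here $x$ is uniform in $[W]$ and $n=(n_v)_{v\notin\Sigma}$. The points $n_va_v$ are independent and $\tau_v$-uniform in $\Omega_\fp$ if $v$ lies below $\fp\mid\fM_j$, and in $U(\fo_v)$ otherwise. The function
$$
B(m,y)=\prod_j\vartheta(m_j)\cdot\phi\big((\log|m_j|_S)_j+\bh_\Sigma-u\big)\,\rho_{T,\Sigma}(\alpha^{-1}a_\Sigma)\,\Phi(\alpha_0^{-1}y\alpha_0\cdot\alpha^{-1}n_\Sigma\alpha)
$$
on $(F_\Sigma^\times)^J\times[N]$ is tame, has level supported in $\Sigma$, and is supported on $m$ in range. We call any function with these properties a {\em test function}.

For $w\in\ker\lambda\cap\R^J$, let $\partial_w$ be the derivative along the flow multiplying the archimedean part of $m_j$ by $e^{tw_j/\sn}$. This flow fixes $\lambda(m)$.

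\begin{prop}\label{prop:S}
For a test function $B$, the sum $\cS(B)$ is negligible if
\begin{itemize}
\item[(i)] $B=\partial_wB_0$, with $w\in\ker\lambda\cap\R^J$ and $B_0$ a test function, or
\item[(ii)] $J=\cI$ and $\int_{[N]}B(m,y)\,dy=0$ for all $m$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:E}(2) and (3)]
If (2) fails, its left side is significant along a sequence with $\|\phi\|_{C^{k+1}}\le1$ and $u/|u|\to\bar u\in\Lambda^*$. As $\bar u$ is a nonnegative combination of the $w_i$, some $w_i$ is supported in $J$. Choose a sufficiently large moderate $R$, smooth $\phi$ at scale $1/R$, and use (1) and \eqref{eq:smooth}. The reduction above then contradicts (i).

In (3) we have $J=\cI$. For fixed $R$, assertion (ii) shows that $I(\phi,\Phi-1)\to0$. Apply \eqref{eq:main} and \eqref{eq:smooth}, and let $R\to\infty$.
\end{proof}

We first treat the functions $B$ which do not depend on $y$.

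\begin{lemm}\label{lemm:tame}
If $B_0=B_0(m)$ is a test function, then $\cS(\partial_wB_0)$ is negligible.
\end{lemm}

\begin{proof}
Sum $B_0$ over $(\fo_S^\times)^J$ and apply Mellin inversion on the idele class groups. We obtain a superposition of functions $\prod\chi_j(m_j)(M_j^{\sn}/|m_j|_S)^{s_j}$, where the Hecke characters $\chi_j$ are trivial on $\R_{>0}$. The coefficients are entire in $s$ and decay rapidly beyond moderate $\Im(s)$ and moderate conductors. By Lemma~\ref{lemm:local}, the resulting Dirichlet series is a product of Hecke $\mathsf L$-functions of the $F_j$ at $1+s_j$, times a function which is holomorphic and moderate for $\Re(s_j)\ge-1/8$. Its only possible poles there are simple, along $s_j=0$.

Start at $\Re(s_j)=1/\log M$ and move the contours, one at a time, to $\Re(s_j)=-1/8$. By the convexity bound, everything except the residue at $s=0$ is negligible. This residue vanishes for $\partial_wB_0$, since $\partial_w$ introduces the factor $-\langle s,w\rangle$.
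\end{proof}

Let $\psi=\prod\psi_v$ be the standard character of $\A/F$, so that $\be(y):=e^{2\pi i\operatorname{Tr}y}$ equals $\prod_{v\nmid\infty}\psi_v(y)$ for $y\in F$. For $y\in F_\infty$, let $\|y\|$ be the distance to $\fo$. We need two cases of \cite[Theorem 8.6]{GT}, as corrected in its erratum.
\begin{itemize}
\item[(W)] Suppose that $\be(\sum\theta_k m^k)$, of bounded degree, has significant mean over a box $|m_i|\ll M_i$ in a power of $\fo$, with $\log M_i\asymp\log M$. Then there is a moderate integer $q\ge1$ with $\|q\theta_k\|\le M^{o(1)}\prod M_i^{-k_i}$ for all $k\ne0$. (Write the $m_i$ in an integral basis and apply Weyl's inequality, \cite[Erratum, Proposition 2.2]{GT}.)
\item[(L)] Consider a periodic polynomial sequence, in several integer variables, on a nilmanifold with a $1/\delta$-rational Mal'cev basis. If it is not $\delta$-equidistributed, then a nontrivial horizontal character of norm $\delta^{-O(1)}$ is constant along it. The exponent depends only on the dimensions and the degree. (Use the case of equal sides, and let the side tend to infinity.)
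\end{itemize}

\section{Commutative radical}

We prove Proposition~\ref{prop:S} in case (A). Linear forms on $N/W$ are functions on $U$. For each $j$, choose a basis $f_0=1,f_1,\dots$ of the affine functions on $N/W$ over $F_j$, adapted to the filtration by order along $D_j^\circ$. Thus, if $k_i$ is the order of $f_i$, the restrictions of the $t^{-k_i}f_i$ to $D_j^\circ$ with a given value of $k_i$ are linearly independent. Write a linear form as $\eta=\sum_i l_{j,i}(\eta)f_i$.

\begin{lemm}\label{lemm:osc}
If $\ord_\fp l_{j,i}(\eta)+k_i\ge0$ for all $i\ge1$, then $\psi_v(\eta(n))=\psi_v(l_{j,0}(\eta))$ on $\Omega_\fp$. Otherwise its mean on $\Omega_\fp$ is $O(q_v^{-1/2})$.
\end{lemm}

\begin{proof}
The first claim is clear. Let $-e<0$ be the least of these numbers, and put $t=\pi t'$, with $\pi$ a uniformizer. On each residue disc in $(t',z)$, the function $\pi^e(\eta-l_{j,0}(\eta))$ is an integral power series. Its reduction $f$ is a nonconstant function of bounded degree on $\G_m\times D_j^\circ$, by the choice of basis. For $e=1$, use the Weil bound. For $e\ge2$, discs on which $df\ne0$ contribute zero, and the other discs have proportion $O(q_v^{-1})$.
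\end{proof}

Expand $B=\sum B_\xi(m)\psi(\xi(y))$. It suffices to treat one $\xi$, of moderate height and integral outside $\Sigma$; in case (ii), $\xi\neq0$. Decompose $\xi=\sum\xi_\chi$ according to the weights $\chi\in\Z^J$ of $\G_m^J$. The phase in \eqref{eq:S} is then $\psi(\eta(xn))$, with
$$
\eta=\sum_\chi m^{-\chi}\xi_\chi.
$$
The integral over $[W]$ vanishes unless $\eta|_W=0$. This holds only for a negligible proportion of $m$, unless all $\xi_\chi$ vanish on $W$, as we now assume.

Suppose that $l_{j,i}(\xi_\chi)\ne0$ for some $j$, some $i\ge1$, and some $\chi$ with $\chi_j>k_i$. Let $\rho$ be the coefficient of the lowest power of $m_j$ in $l_{j,i}(\eta)$. It is a nonzero Laurent polynomial in the other variables, and we may discard its zeros. Lemma~\ref{lemm:osc} bounds the mean of the phase by
$$
M^{o(1)}\big(\Nm\gcd(\fM_j,\rho)/\Nm\fM_j\big)^{1/2}.
$$
Its average over $\fM_j$ is negligible, by the divisor bound.

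In the remaining case, put $c_{j,\chi}=l_{j,0}(\xi_\chi)\in F_j$ and $P(\chi)=\{j\mid\chi_j>0\}$. Let $\psi_{\fM_j}$ be the product of the $\psi_v$ over $\fp\mid\fM_j$, where $F_{j,\fp}=F_v$. The phase equals
$$
\prod_\chi\Psi_\chi,\qquad \Psi_\chi=\prod_{j\in P(\chi)}\psi_{\fM_j}(c_{j,\chi}m^{-\chi}).
$$
Call $\chi$ {\em rational} if all $c_{j,\chi}$, $j\in P(\chi)$, are equal to one element $c_\chi\in F$. By reciprocity, we then have $\Psi_\chi=\bar\psi_\Sigma(c_\chi m^{-\chi})$. This function is tame by \eqref{eq:balance}, and it is killed by $\partial_w$. If all weights are rational, then (i) follows from Lemma~\ref{lemm:tame}. In case (ii) this cannot happen: we would have $\ord_{D_j}(\xi_\chi-c_\chi)\ge\chi_j$ for all $j$ and $\chi$, contrary to Proposition~\ref{prop:geom}(4).

Tame factors separate into functions of the individual $m_j$, by Fourier inversion. Case (A) is therefore reduced to the following estimate.

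\begin{prop}\label{prop:roots}
Let $\cX$ be a nonempty set of weights, none of them rational, and let $|b_j|\le1$. Then
$$
\prod_jM_j^{-\sn}\sum_{(\fM,m)}\prod_jb_j(\fM_j,m_j)\prod_{\chi\in\cX}\Psi_\chi
$$
is negligible.
\end{prop}

Put $H=M^\sigma$, with $\sigma>0$ small and fixed. A {\em $d$-cube} $Q$ is a family $m+\omega\cdot h$ in $\fo$, indexed by $\omega\in\{0,1\}^d$, with steps $h_i=O(H)$. We write $\Delta_Q$ or $\Delta_h$ for the associated iterated difference. The first lemma is in the spirit of the work of Gowers \cite{Gow} and Manners \cite{Ma} on approximate polynomials.

\begin{lemm}\label{lemm:cube}
Let $\Theta$ be a function with values in $F_\infty/\fo$, defined on part of a box of side $\asymp H$. Suppose that $\|\Delta_Q\Theta\|\le\epsilon$ for a significant proportion of the $d$-cubes in the box. Then, for every fixed $K$, its domain contains a $K$-cube with nonzero steps, at whose base point all differences of order at least $d$ have norm at most $2^K\epsilon$.
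\end{lemm}

\begin{proof}
We construct steps $k_1,\dots,k_s$ and a set $A_s$ of significant density with the following property. For each $x\in A_s$ and $I\subset\{1,\dots,s\}$, the difference $\Delta_h\Delta_{k_I}\Theta(x)$ is defined and has norm at most $2^s\epsilon$, for a significant proportion of the tuples $h$ of length $d_I=\max(d-|I|,0)$. The case $s=0$ follows by averaging, and $s=K$ gives the lemma.

For each $I$ with $d_I\ge1$, choose independently a random tuple $h_I$ of length $d_I-1$ and a random point $y_I$ of the box. Let $A'$ be the set of $x\in A_s$ such that
$$
\|\Delta_{h_I}\Delta_{k_I}\Theta(x)-\Delta_{h_I}\Delta_{k_I}\Theta(y_I)\|\le2^s\epsilon\quad\text{for all these }I.
$$
Its expected density is significant. By Cauchy--Schwarz, there are $k_{s+1}\ne0$ and a set $A_{s+1}$ of significant density such that, for each $x\in A_{s+1}$, both $x$ and $x+k_{s+1}$ lie in $A'$ with significant probability. Subtracting gives the property for $I\cup\{s+1\}$. If $d_I=0$, it follows because both points lie in $A_s$.
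\end{proof}

A function on $\{0,1\}^K$ is uniquely a multilinear polynomial, whose coefficients are its differences at $0$. This defines its degree.

\begin{lemm}\label{lemm:root}
Let $m=m_0+\sum_{i=1}^Kk_i\omega_i$, with $m_0\in F$ and $k_i\in F^\times$. Let $f\in F[Y]$ have degree $t\ge1$. Suppose that $f(\nu)=mg$ on $\{0,1\}^K$, where $\nu$ and $g$ are $F$-valued of degree at most $d$. If $K$ is large in terms of $d$ and $t$, then $f$ has a root in $F$.
\end{lemm}

\begin{proof}
The associated graded ring is $F[y_1,\dots,y_K]/(y_i^2)$, with $y_i=k_i\omega_i$, and the leading form of $m$ is $\varsigma=\sum y_i$. For $l<K/2$, multiplication by $\varsigma$ is injective in degree $l$ \cite{Go}. Moreover, a form of degree $l$ is divisible by $\varsigma$ if it is killed by all products $\prod_{a=1}^l(\partial_{i_a}-\partial_{j_a})$ over disjoint pairs $i_a<j_a$ \cite{GJ}.

Suppose that $l=\deg\nu\ge1$, and let $\bar\nu$ be the leading form. By injectivity, $\varsigma$ divides $\bar\nu^t$. Embed $F$ in $\mathbb C$, and partition $\mathbb C$ into $\{0\}$ and finitely many sectors of angle less than $\pi/t$. By Ramsey's theorem, there is a large set of indices on which the part containing $\prod(\partial_{i_a}-\partial_{j_a})\bar\nu$ depends only on the order pattern of the pairs.

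Suppose that some pattern gives a nonzero value. Replace each of its $2l$ indices by a block of $tl$ consecutive indices, and match paired blocks in order. This gives $l$ families of pairs. Substitute $y_i=z_{ij}$ and $y_j=-z_{ij}$ for these pairs, where $z_{ij}^2=0$, and set the other variables to zero. Then $\varsigma$ maps to zero. The coefficients of the image of $\bar\nu$ having a given multidegree in the $l$ families either all vanish or lie in one sector, and those of multidegree $(1,\dots,1)$ are nonzero. Let $\mu$ be the lexicographically largest multidegree which occurs. Each coefficient of multidegree $t\mu$ in the $t$-th power is a nonempty sum of numbers from an open half-plane. This contradicts $\varsigma\mid\bar\nu^t$.

Hence $\bar\nu=\varsigma\bar\nu_1$ on a face through $0$ of large dimension. On this face, replace $\nu$ by $\nu-m\nu_1$. This lowers the degree and preserves the hypothesis, with a larger bounded $d$. Eventually $\nu$ is constant. Injectivity then forces $g=0$, so $f(\nu)=0$.
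\end{proof}

\begin{lemm}\label{lemm:one}
Let $A$ be a set of elements $m$ in range for the index $j$, each given with an ideal $\fM(m)$ of $F_j$ of squarefree relative norm $m\fo_S$. Let $\Theta\colon A\to F/\fo$, let $p\in F[Y]$ have degree less than $e$ and coefficients bounded in $F_\infty$, and let $\gamma\in F_j$ have height $M^{O(1)}$. Suppose that, for every lift $\tilde\Theta\in F$ of $\Theta(m)$,
$$
m^e\tilde\Theta-p(m)\in\fo,\qquad m^e\tilde\Theta-p(m)\equiv\gamma\pmod{\fM(m)}.
$$
Suppose also that $\|\Delta_Q\Theta\|\le M^{o(1)}M_j^{-e}$ for a significant proportion of the $d$-cubes with base point $O(M_j)$. Then $b\gamma\in\fo$ for some positive integer $b\le H^{O(1)}$, where the exponent is independent of small $\sigma$.
\end{lemm}

\begin{proof}
Restrict to a suitable box of side $\asymp H$. Cover the possible values of $\Delta_Q\Theta$ by a moderate number of balls of radius $M_j^{-e}/\log M$. By Cauchy--Schwarz, $\|\Delta_Q\Theta\|=o(M_j^{-e})$ for a significant proportion of $(d+1)$-cubes. Take a $K$-cube $m(\omega)=m_0+\sum k_i\omega_i$ from Lemma~\ref{lemm:cube}. Lift the coefficients of $\Theta$ on this cube to $F$, so that they are bounded, and are $o(M_j^{-e})$ in degrees above $d$. The coefficients of $\nu=m^e\tilde\Theta-p(m)$ lie in $\fo$, and are $o(1)$ in degrees above $d+e$. Hence $\deg\nu\le d+e$.

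Let $f\in\fo[Y]$ be the minimal polynomial of $\gamma$ over $F$, multiplied by an integer of size $M^{O(1)}$ so that $g=f(\nu)/m$ takes values in $\fo$. Expand $1/m$ as a geometric series in the $k_i/m_0$, which are $O(M_j^{-1/2})$. The coefficients of $g$ are then $o(1)$, hence zero, above a degree which is independent of $K$ and $\sigma$. For large $K$, Lemma~\ref{lemm:root} gives $\gamma\in F$.

Now $\nu-\gamma=mg_1$, with $\deg g_1<K/2$. Starting from the top degree, solve for the homogeneous parts of $g_1$ in terms of the nonconstant coefficients of $\nu$. Each step inverts an injective matrix with entries $0$ or $k_i$. By Cramer's rule, $g_1$ has a denominator of size $H^{O(1)}$. So does $\gamma=\nu(0)-m_0g_1(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roots}]
Suppose that the expression is significant.

{\em Step 1.} By the divisor bound, we may assume that $\fM_j$ is a function of $m_j$ on the support of $b_j$. Write $\chi=\chi^+-\chi^-$. Let $\theta_\chi\in F/\fo$ be the class which is congruent to $c_{j,\chi}m^{-\chi^+}$ at the primes of $\fM_j$, for $j\in P(\chi)$, and is integral elsewhere. It depends only on the variables in $P(\chi)$; put $\theta_\chi=0$ where this does not define it. Then $\Psi_\chi=\be(m^{\chi^-}\theta_\chi)$.

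Let $P$ be maximal among the sets $P(\chi)$, $\chi\in\cX$. Remove the coprimality conditions, except those within $P$, by M\"obius inversion. Truncation at norm $R'$ costs $M^{o(1)}/R'$. So we may fix the common divisors, of moderate norm, and absorb them in the $b_j$.

Let $d$ exceed all $|\chi_j|$. Split the variables in $P$ into boxes of side $H$, and apply Cauchy--Schwarz $d$ times in each of them. This removes the $b_i$ with $i\notin P$. It also removes every term with $P(\chi)\ne P$, since such a term is a polynomial of degree less than $d$ in some variable of $P$. Thus, for a significant proportion of products $\mathbf Q=\prod_{j\in P}Q_j$ of $d$-cubes, all vertices are coprime tuples in the supports, and
$$
\E_{m_{J\setminus P}}\,\be\Big(\sum_{P(\chi)=P}m^{\chi^-}\Delta_{\mathbf Q}\theta_\chi\Big)
$$
is significant. Fix one of the exponents $k=\chi^-$ occurring here; it is nonzero by \eqref{eq:balance}. Let $\cX'$ be the set of $\chi\in\cX$ with $P(\chi)=P$ and $\chi^-=k$. Fix $j\in P$ and put $e=\max_{\cX'}\chi_j$. By (W) and \eqref{eq:balance}, there is a moderate $q$ such that
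$$
\Big\|q\Delta_{\mathbf Q}\sum_{\chi\in\cX'}\theta_\chi\Big\|\le M^{o(1)}\prod M_i^{-k_i}\le M^{o(1)}M_j^{-e}
$$
for a significant proportion of $\mathbf Q$.

{\em Step 2.} Put $P'=P\setminus\{j\}$, fix $\mathbf Q'=\prod_{i\in P'}Q_i$, and consider $\Theta(m_j)=q\Delta_{\mathbf Q'}\sum_{\cX'}\theta_\chi$. Define $\theta'_\chi$ like $\theta_\chi$, with the variable $m_j$ omitted. Put
$$
\gamma_l=q\sum_{\chi\in\cX',\,\chi_j=l}c_{j,\chi}\Delta_{\mathbf Q'}m_{P'}^{-\chi},\qquad
\beta_l\equiv q\sum_{\chi\in\cX',\,\chi_j=l}\Delta_{\mathbf Q'}\theta'_\chi\pmod\fo,
$$
where $\beta_l\in F$ is bounded in $F_\infty$. Then $\Theta$ is congruent to $\sum\gamma_lm_j^{-l}$ at the primes of $\fM_j$, and to $\sum\beta_lm_j^{-l}$ at the primes dividing a vertex of $\mathbf Q'$. It is integral elsewhere. Lemma~\ref{lemm:one} applies with $p=\sum\beta_lY^{e-l}$. For a significant proportion of $\mathbf Q'$ we obtain
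\begin{equation}\label{eq:den}
b(\gamma_e-\beta_e)\in\fo,\qquad 1\le b\le H^{O(1)}.
\end{equation}

{\em Step 3.} Put $\cX''=\{\chi\in\cX'\mid\chi_j=e\}$. The rational functions $\Delta_{\mathbf Q'}m_{P'}^{-\chi}$ of base points and steps, for $\chi\in\cX''$, are linearly independent, as one sees by letting the steps tend to infinity. A nontrivial combination vanishes for a proportion $O(1/H)$ of $\mathbf Q'$. Apply to \eqref{eq:den} the $F$-linear forms on $F_j$ which vanish on $F$. We find that $c_{j,\chi}\in F$ for all $\chi\in\cX''$.

These weights are not rational. Hence there are $i\in P'$ and $\chi\in\cX''$ with $c_{i,\chi}\ne c_{j,\chi}$. Fix $i$, and let $l$ be the largest $\chi_i$ among such $\chi$. Omit $i$ from $P'$ and $\mathbf Q'$ to get $P''$ and $\mathbf Q''$, and put
$$
\rho=\sum_{\chi\in\cX'',\,\chi_i=l}(c_{j,\chi}-c_{i,\chi})\Delta_{\mathbf Q''}m_{P''}^{-\chi}\in F_i.
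$$
Let $m_i$ be the base point of $Q_i$, let $h$ be its steps, and put $h^*=\prod_{\omega\ne0}\omega\cdot h$. Discarding a proportion $O(1/H)$, we may assume that $\rho h^*\ne0$.

Let $\fp\mid\fM_i$ be prime to $bqh^*$. Among the vertices of the cubes forming $\mathbf Q'$, it divides only $m_i$. At $\fp$, the coefficient of the highest pole $m_i^{-l}$ in $\gamma_e-\beta_e$ is $\pm q\rho$. So \eqref{eq:den} forces $\fp\mid\rho$. Thus $\fM_i$ is the product of a divisor of the numerator of $\rho$ and an ideal of norm $H^{O(1)}$. For fixed $\mathbf Q''$, this leaves $M^{o(1)}H^{O(1)}$ values of $m_i$. For small $\sigma$ this is a negligible proportion, a contradiction.
\end{proof}

\section{Arbitrary radical}

Case (B) rests on an equidistribution theorem for a nilpotent analog of Kloosterman fractions. Let $N$ be any unipotent group, and fix morphisms $\su_1,\dots,\su_k\colon\G_m^k\to N$. For a pairwise coprime tuple $m$ in range, let $x(m)\in N(\A)$ have component $\su_i(m)$ at the primes dividing $m_i$, and component $1$ elsewhere.

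Call a homomorphism $\eta\colon N\to\G_a$ {\em degenerate} if there is a Laurent polynomial $f$ such that, for each $i$, the function $\eta\su_i-f$ has no pole along $m_i=0$. If $\eta$ is not degenerate, then some $\eta\su_i-\eta\su_{i'}$ contains a monomial with poles along both $m_i=0$ and $m_{i'}=0$.

\begin{prop}\label{prop:nil}
Assume that no nonzero $\eta$ is degenerate, and that all monomials occurring in the $\log\su_i$ are moderate at $(M_1,\dots,M_k)$. Let $B$ be a test function with $\int B(m,y)\,dy=0$; it may also depend on $m$ modulo any moderate integer. Then
$$
\prod M_i^{-\sn}\sum_{m\ \mathrm{coprime}}B(m,x(m))
$$
is negligible.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:S} in case (B)]
The torus $D_j^\circ$ is smooth and affine, with trivial normal bundle. Hence its infinitesimal neighborhoods in $X$ are products $D_j^\circ\times\operatorname{Spec}F[t]/(t^C)$. Truncating the expansion of $\log n$ in these coordinates gives a morphism $n_j(t,z)$ from a split torus to $N$. For large $C$ and $v\mid m_j$, we may replace $n_v$ in \eqref{eq:S} by $n_j(t,z)$, with $t$ uniform in $m_j\fo_v^\times$ and the coordinates of $z$ uniform in $\fo_v^\times$.

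We put the integral over $[W]$ in the same form. Let $n_0(t,z)=\prod_l\exp(z_l\xi_l/t)$, where $(\xi_l)$ is a basis of $\operatorname{Lie}W$ adapted to a central series. Take any $m_0$ with conjugates of size $M_0=M^A$, prime to $\Sigma$ and to the $m_j$. Replace $x$ by $n_0(t,z)$ placed at the primes of $m_0$, with $(t,z)$ distributed as above. The integrand on $[W]$ has level and derivatives of size $M^{O(1)}$. Integrate out one central coordinate at a time. Nontrivial characters give normalized Ramanujan sums, with total contribution $M^{O(1)}M_0^{-1/2}$. So the replacement has negligible error if $A$ is large.

For each $j\in J\cup\{0\}$ and each parameter of $n_j$, introduce two more variables $m',m''\in\fo$. Put $t=m_jm'/m''$, respectively $z_l=m'/m''$. Given $(m_j)_{j\in J}$, choose $m_0$ and the new variables at random, prime to $\Sigma$ and with all variables pairwise coprime. The weight is $\prod|\Nm(m'm'')|^{-1}$ times fixed bump functions on $F_\infty^\times$ of $m_0/M_0$, of each $m'/M_0^A$, and of each parameter. For large $A$, M\"obius inversion and counting lattice points give the following, up to negligible errors.
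\begin{itemize}
\item The total weight is a constant times $\prod_{j\in J}\prod_{v\mid m_j}c_v$, where $c_v=1+O(q_v^{-1})$.
\item Given $m_0$, the parameters are independent, as far as functions with level and derivatives of size $M_0^{O(1)}$ are concerned. They have the uniform distributions above at the primes of $m_j$ and of $\Sigma$, and a fixed distribution at infinity.
\end{itemize}
Put $\su_j=\lambda(m)^{-1}n_j(t,z)\lambda(m)$ for $j\in J\cup\{0\}$, and $\su_i=1$ for the variables $m',m''$. Then $\cS(B)$ becomes a weighted mean of $B(m,x(m))$ over all the variables. The weight is tame, except for multiplicative factors of the form $\sum_{\fd\mid m_j}g(\fd)$, with $\sum|g(\fd)|\Nm\fd^{-2/3}<\infty$. These can be truncated at moderate norm, so Proposition~\ref{prop:nil} holds with this weight. The coordinates of the $\su_i$ are Laurent polynomials in $\lambda(m)$ and the parameters, so their monomials are moderate.

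Suppose that $\eta\ne0$ is degenerate. Choose $f$ to involve only such monomials, and choose a one-parameter subgroup $s$ with $\eta s=\mathrm{id}$. Then $s(-f)\su_is(f-\eta\su_i)$ takes values in $\ker\eta$. Repeating this, we obtain
$$
\su_i=\gamma\,\su_i'\,\kappa_i,
$$
where $\kappa_i$ is regular along $m_i=0$ and $\gamma$ is a function of $\lambda(m)$ and the parameters. The $\su_i'$ take values in a subgroup $N'$ for which the hypothesis of Proposition~\ref{prop:nil} holds. These objects depend only on $J$. Multiplying on the left by $\gamma^{-1}\in N(F)$, we may replace $x(m)$ by $x'(m)\gamma_\Sigma^{-1}$. Proposition~\ref{prop:nil} now shows that $\cS(B)-\cS(\bar B)$ is negligible, where
$$
\bar B(m)=\E_{t,z}\int_{[N']}B(m,y\gamma_\Sigma^{-1})\,dy.
$$
The map $B\mapsto\bar B$ commutes with $\partial_w$. So (i) follows from Lemma~\ref{lemm:tame}.

For (ii), it suffices to show that no $\eta\ne0$ is degenerate when $J=\cI$. Decompose $\eta=\sum\eta_\chi$ into weights. Then $\eta\su_j=\sum m^{-\chi}\eta_\chi(n_j(t,z))$, and there is no cancellation between different $\chi$. Each nonconstant monomial in $(t,z)$ has a pole along some $m'$ or $m''$, and $\su_i=1$ for these variables. Degeneracy therefore forces $\eta_\chi|_W=0$, by taking $j=0$. For $j\in J$, it forces $\eta_\chi(n_j)=c_{j,\chi}+O(t^{\chi_j})$, where the constants with $\chi_j>0$ are equal. This contradicts Proposition~\ref{prop:geom}(4).
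\end{proof}

It remains to prove Proposition~\ref{prop:nil}. Put $H=M^\sigma$, with $\sigma$ small, and $H_i=M_i/H^2$. We use lines $m(j)=m+jh$, where $j\in\Z$, $1\le j\le H$, and $h_i\in\fo$ lies in a box of side $H_i$ about the origin. The resultants
$$
q_{ii'}=m_ih_{i'}-m_{i'}h_i
$$
are constant along a line. We first construct weights which force them to factor.

Consider the pair $(1,2)$, and put $Q=M_1M_2/H^2$. Fix a large $t$, and put $Y=Q^{1/(t+1)}$. Let $r=r_1\cdots r_t$, where each $r_a$ is uniform in a set of $\gg Y^{\sn}/\log Y$ prime elements of degree one, with conjugates of size $\asymp Y$. We arrange that the sets belonging to different $a$ or to different pairs have no norm in common. Put
$$
\sw_{12}(q)=\E_r|\Nm r|\mathbf 1_{r\mid q}\quad(q\ne0),\qquad \sw_{12}(0)=0.
$$
This function is moderate for $q\ll Q$.

\begin{lemm}\label{lemm:cut}
For small $\sigma$ and every fixed $t$, the mean over coprime $m_1,m_2$ in range of
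$$
\sup_{|b_1|,|b_2|\le1}\big|\E_{h_1,h_2}b_1(h_1)b_2(h_2)(\sw_{12}(q_{12})-1)\big|
$$
is negligible.
\end{lemm}

\begin{proof}
Multiply $\sw_{12}-1$ by a smooth cutoff which is $1$ on all values of $q_{12}$. Regard the result as a function $\sF=\sum c_\xi\be(\xi\,\cdot)$ on $\fo/P\fo$, where $P\asymp Q$ is an integer. Here $\xi\in P^{-1}\fd^{-1}/\fd^{-1}$, and $\fd$ is the different.

We claim that $\epsilon=\max|c_\xi|$ is negligible. Suppose that $c_\xi$ is significant. Write $q=r_1\cdots r_ty$, separate the cutoff by Fourier inversion, and remove the weights by Cauchy--Schwarz. By (W), $\|d\xi\|\le M^{o(1)}/Q$ for a moderate integer $d$. The same holds if the significant contribution comes from the constant $1$. Every $r$ is prime to $d$. Summing over residue classes modulo $d$, we see that $|\Nm r|\mathbf 1_{r\mid q}$ and $1$ contribute equally to $c_\xi$, up to $M^{o(1)}/Y$. This proves the claim.

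For $f$ on $\fo/P\fo$, let $\mathcal B_f(m,x)\ge0$ be the fourth power of the box norm of
$$
(h_1,h_2)\mapsto f(x+m_1h_2-m_2h_1).
$$
In this norm we weight $h_i$ by a nonnegative Schwartz majorant of its box, whose Fourier transform is supported within $O(1/H_i)$ of $0$. The supremum in the lemma is $O(\mathcal B_{\sF}(m,0)^{1/4})$. Averaging over all $m$ in range and all $x$ gives
$$
\E_{x,a,b}f(x)\overline{f(x+a)f(x+b)}f(x+a+b),\qquad a=m_1(h_2'-h_2),\quad b=m_2(h_1-h_1').
$$
The variables $a$ and $b$ are independent. Away from $h_i=h_i'$, they have moderate densities modulo $P$, by the divisor bound. Expanding $f(x+a+b)$ in characters and using Parseval's identity, we get
\begin{equation}\label{eq:box}
\E_{m,x}\mathcal B_f\ll M^{o(1)}\|\hat f\|_\infty\|f\|_2^3+\|f\|_\infty^4/\min H_i.
\end{equation}

A nonnegative trigonometric polynomial is bounded by its mean times its number of frequencies. Each frequency $\zeta$ of $\mathcal B_f(m,\cdot)$ satisfies
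$$
\zeta m_1=a_1+O(1/H_2),\qquad \zeta m_2=a_2+O(1/H_1),\qquad a_i\in\fd^{-1}.
$$
Thus $l=a_1m_2-a_2m_1$ is $O(H^2)$. For coprime $m$, each $l$ gives $O(1)$ frequencies, so there are $O(H^{2\sn})$ in all. Given $\zeta$, $m_2$, and $l\ne0$, the element $m_1$ is determined modulo an ideal of norm $\gg(M_2/H^2)^{\sn}$. Hence a given $\zeta$ occurs with $l\ne0$ for a proportion at most $H^{O(1)}/\min M_i$ of the pairs $m$.

Write $\sF=f_1+f_2$, where $f_1$ contains the terms with $|c_\xi|\ge H^{-2\sn-1}$. There are $H^{O(1)}$ such terms, and $\|f_i\|_\infty\le H^{O(1)}$. For $f_2$, the bound \eqref{eq:box} and the count of frequencies give $\E_m\mathcal B_{f_2}(m,0)\le M^{o(1)}/H$. For $f_1$, discard a proportion $O(1/H)$ of the pairs $m$, on which we bound $\sF$ trivially, so that only $l=0$ occurs. There are then $O(1)$ frequencies, and \eqref{eq:box} gives the bound $M^{o(1)}(\epsilon+1/H)$.
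\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nil}]
Suppose that the mean is significant. Let $N=N_1\supset N_2\supset\cdots$ be the lower central series. Expand $B$ in characters of the successive quotients and pass to a quotient of $N$. We may then assume that $N_{s+1}=1$, and that $B$ transforms by a nontrivial character of $[N_s]$.

We choose $\sigma$ first, then a large $t$, then a large integer $e$, and finally $Z=M^{\sigma'}$ with $\sigma'$ very small. From now on, $Y$ is the largest of the numbers $Y$ attached to the pairs.

\medskip
{\em Step 1: choice of a line.} For each pair $i<i'$ and each $1\le a\le s$, fix a {\em special} prime $\ell$ of $F$ of degree one, so that their norms are distinct primes of size $\asymp Z$. Let $\sw^*$ be the product, over the special primes, of $\Nm\ell^e$ times the indicator function of the conditions $\ell^e\mid q_{ii'}$ and $\ell\nmid h_1\cdots h_k$. Put
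$$
\sw(m,h)=\sw^*\prod_{i<i'}\sw_{ii'}(q_{ii'}).
$$
Split $h$ into classes modulo the $\ell^e$, and use Lemma~\ref{lemm:cut} to replace the $\sw_{ii'}$ by $1$, one at a time. For small $\sigma'$, this shows that $|\E_h\sw-1|$ has negligible mean over coprime $m$ in range. We may therefore insert $\E_h\sw$ in our sum. Since $\sw$ is constant along lines, we may also average the summand over $j$.

Since $\sw\le M^{o(1)}\sw^*$, we may discard any set of lines of negligible $\sw^*$-mass. Let $\rho_i=-m_i/h_i$ be the root of $m_i(j)$. We obtain a line on which the mean over $j$ is significant, and which has the following properties.
\begin{itemize}
\item[(a)] Each $q_{ii'}$ equals $r_1\cdots r_ty$ with $y\ll Y$, and its conjugates have size at least $M_iM_{i'}H^{-2}Z^{-1}$.
\item[(b)] If $\ell$ belongs to $(i,i')$, then $\ord_\ell q_{ii'}=e$, and $\ell^{-e}$ times the product of all resultants is prime to $\Nm\ell$.
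\item[(c)] Let $\ell$ belong to $(i,i')$, and let $\eta\colon N\to\G_a$ have height at most $Z^c$. Write $\eta\su_i-\eta\su_{i'}=\sum f_{b,b'}m_i^{-b}m_{i'}^{-b'}$, with $f_{b,b'}$ a Laurent polynomial in the other variables. Then every nonzero $f_{b,b'}$ is an $\ell$-adic unit at $m(\rho_i)$.
\end{itemize}
For (c), note that the other variables are uniform modulo $\ell$. So each $\eta$ excludes mass $O(1/Z)$, and we take $c>0$ small.

\medskip
{\em Step 2: reciprocity on the line.} The linear functions $\epsilon_{ii'}=-h_im_{i'}(j)/q_{ii'}$ satisfy $\epsilon_{ii'}+\epsilon_{i'i}=1$. Choose an integral polynomial $p$ such that $p$ and $p-1$ vanish to high order at $0$ and at $1$, respectively. Put
$$
\log\gamma(j)=\sum_i\Big(\prod_{i'\ne i}p(\epsilon_{ii'})\Big)\log\su_i(m(j)).
$$
By the Campbell--Hausdorff formula, $\gamma^{-1}\su_i$ is regular along $m_i(j)=0$, with denominators dividing a fixed power of $q=\prod_{i<i'} q_{ii'}$. Hence $\gamma(j)^{-1}x(m(j))$ is integral outside $\Sigma$ and the primes of $q$. At $v\mid q$, $v\notin\Sigma$, its coset modulo $N(\fo_v)$ depends only on $j$ modulo $v^{C\ord_vq}$. So does the coprimality condition at $v$. The analogous statement holds at the primes of the level, with an extra moderate modulus. At infinity, (a) shows that $\gamma(j)$ is constant up to a factor within $Z^{O(1)}/H$ of the identity.

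Restrict $j$ to a progression $j_0+P\Z$. We choose $P$ to fix the components above all nonspecial rational primes which divide the level or one of the norms $\Nm y$ in (a). We also let each special norm divide $P$ exactly once. Then $P\le Y^{O(1)}$, with an exponent independent of $t$. For a suitable $j_0$, the mean is still significant and no special prime divides any $m_i(j_0)$.

On this progression $B(m(j),\cdot)$ is, up to a negligible error, a fixed tame function $\Phi$. Its argument can be written as
$$
g_0\,g_1(j)\cdots g_{t'}(j),
$$
with $t'$ bounded and factors supported at disjoint sets of places. Here $g_0$ is constant. For $1\le a\le s$, the factor $g_a$ is $\gamma(j)^{-1}$ at the special primes with index $a$. Each remaining factor lies above one rational prime $|\Nm r_b|$. As functions on the progression, the $g_a$ have pairwise coprime periods $P_a\le Y^{O(1)}$.

\medskip
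{\em Step 3: differencing.} Let $\mathcal C\subset N^{\{0,1\}^{t'}}$ be the Host--Kra cube group, generated by the diagonal and the copies of $N$ on the upper facets \cite{HK}. An element of $\mathcal C$ is determined by its vertices $I$ with $|I|\le s$ (see \cite[Appendix E]{GT2}). So $\mathcal C$ is a closed subgroup of the corresponding power of $N$.

A tame function on $[\mathcal C]$ extends to a tame function on this power of $[N]$. Indeed, write it as the periodization of a function with fixed compact support, extend the latter to a fixed thin neighborhood of $\mathcal C$, and periodize again. Apply this to $\Phi$ evaluated at the top vertex. With $g_I=\prod_{a\in I}g_a$, we get
$$
\Phi(g_0g_1\cdots g_{t'})=\tilde\Phi\big((g_0g_I)_{|I|\le s}\big).
$$
Put $I_0=\{1,\dots,s\}$. The group $\mathcal C$ contains $N_s$ on the face of vertices containing $I_0$. After a projection, we may therefore assume that $\tilde\Phi$ has the central character of $\Phi$ in the variable $I_0$.

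Separating variables, we find a tame $\Phi'$ with this central character such that
$$
\Phi'(g_0g_1(j)\cdots g_s(j))\prod_{|I|\le s,\ I\ne I_0}f_I(j)
$$
has significant mean. Here $|f_I|\le1$ and $f_I$ has period $\prod_{a\in I}P_a$; these factors include the coprimality conditions.

For each $I$ choose $a(I)\in I_0\setminus I$. Shift along the progression by $k_I\prod P_a$ steps, where $1\le k_I\le P_{a(I)}$ and the product is over $(I\cup I_0)\setminus\{a(I)\}$. These shifts have size $Y^{O(1)}$, which is negligible compared with $H/P$ when $t$ is large. Since $f_I$ does not depend on $k_I$, Cauchy--Schwarz in each $k_I$ removes all the $f_I$.

Let $K_a\ge1$ be the number of $I$ with $a(I)=a$; it does not depend on $e$. Put $\Omega=\prod_{a\le s}\{0,1\}^{K_a}$. We conclude that
\begin{equation}\label{eq:cubes}
\E\prod_{\omega\in\Omega}\Phi'_\omega\Big(g_0\prod_{a\le s}g_a\big(j_0+P(j_a+\omega_a\cdot k_a)\big)\Big)
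\end{equation}
is significant. Here $\Phi'_\omega$ is $\Phi'$ or its conjugate, and $j_a\in\Z$, $k_a\in\Z^{K_a}$ are independent and uniform modulo $P_a$.

\medskip
{\em Step 4: a horizontal obstruction.} Let $\mathcal N\subset N^\Omega$ be generated by the copies of $N$ on the slices where one $\omega_a$ is fixed. Commutators of length $s$ show that $\mathcal N$ contains $N_s$ at a single vertex. Hence $\prod\Phi'_\omega$ has mean zero on $[\mathcal N]$.

The points in \eqref{eq:cubes} lie in $\mathcal N(\A)$. On our progression, $\log\gamma$ is an $\ell$-adic power series. It can be truncated at degree $O(e)$ without changing the coset modulo $N(\fo_\ell)$. Apply strong approximation to the coefficients. The points then form a periodic polynomial sequence on the quotient of $\mathcal N(F_\infty)$ by a congruence subgroup of moderate level.

By (L), there are homomorphisms $\eta_{a,\omega_a}\colon N\to\G_a$ of moderate height, not all zero, such that
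$$
\prod_{a,\omega_a}\psi\Big(\eta_{a,\omega_a}g_a\big(j_0+P(j_a+\omega_a\cdot k_a)\big)\Big)
$$
is constant. Choose $\eta=\eta_{a,\omega_a}\ne0$, and put $K=K_a$. For each coordinate of $\omega_a$, there is a shift of $(j_a,k_a)$ which adds $1$ to $j_a+\omega_a\cdot k_a$ and fixes the forms differing from it in that coordinate. Take these $K$ differences, and recall that the special primes have distinct norms. For $\varphi=\eta\gamma$ and every special $\ell$ with index $a$, we get
\begin{equation}\label{eq:int}
\Delta_P^K\varphi(j)\in\fo_\ell\qquad\text{for all }j\in j_0+P\Z.
\end{equation}

Since $\eta$ is not degenerate, some $f=\eta\su_i-\eta\su_{i'}$ has a coefficient $f_{b,b'}\ne0$ with $b,b'\ge1$. Take $b$ maximal, then $b'$ maximal, and let $\ell$ belong to $(i,i')$. Consider the rational function
$$
\mathsf R(j)=(j-\rho_i)^{b-1}\big((-1)^K\Delta_P^K\varphi(j)-\eta\su_{i'}(m(j))\big).
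$$
It has degree $O(K)$, is regular at $\rho_{i'}$, and has the same residue at $\rho_i$ as $(j-\rho_i)^{b-1}f(m(j))$. Its poles are $\ell$-integral. By (b), those other than $\rho_i$ differ from $\rho_i$ by elements of order at most $1$ at $\ell$. By \eqref{eq:int}, it takes $\ell$-integral values on $j_0+P\Z$. Interpolating its numerator, we find that its residue at $\rho_i$ has order at least $-O_K(1)$, independently of $e$.

On the other hand, the terms of $f$ without a pole along $m_{i'}=0$ have $\ell$-integral residues. The other terms contribute
$$
h_i^{-b}\sum_{1\le b''\le b'}f_{b,b''}(m(\rho_i))\,m_{i'}(\rho_i)^{-b''}.
$$
By (b) and (c), this has order $-eb'$. For large $e$ we have a contradiction.
\end{proof}

This completes the proof of Proposition~\ref{prop:S}, and of Theorems~\ref{theo:main} and~\ref{theo:zeta}.

\begin{thebibliography}{FMT89}

\bibitem[BM90]{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).

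\bibitem[BT98]{BT} V. Batyrev and Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. 7 (1998).

\bibitem[Bri86]{Br} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. 55 (1986).

\bibitem[CT01]{CT1} A. Chambert-Loir and Yu. Tschinkel, \emph{Fonctions z\^eta des hauteurs des espaces fibr\'es}, in: Rational points on algebraic varieties, Progr. Math. 199 (2001).

\bibitem[CT02]{CT2} A. Chambert-Loir and Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002).

\bibitem[FMT89]{FMT} J. Franke, Yu. Manin, and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[Got66]{Go} D. Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem[Gow01]{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).

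\bibitem[GJ73]{GJ} J. Graver and W. Jurkat, \emph{The module structure of integral designs}, J. Combin. Theory Ser. A 15 (1973).

\bibitem[GT10]{GT2} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem[GT12]{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012); erratum, arXiv:1311.6170.

\bibitem[HB01]{HB} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. 82 (2001).

\bibitem[HK05]{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem[Man18]{Ma} F. Manners, \emph{Quantitative bounds in the inverse theorem for the Gowers $U^{s+1}$-norms over cyclic groups}, arXiv:1811.00718.

\bibitem[Pey95]{Pe} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

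\bibitem[Pey21]{Pe2} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in: Lecture Notes in Math. 2276 (2021).

\bibitem[Ros63]{Ro} M. Rosenlicht, \emph{Questions of rationality for solvable algebraic groups over nonperfect fields}, Ann. Mat. Pura Appl. 61 (1963).

\bibitem[ST15]{ST} J. Shalika and Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of unipotent groups}, arXiv:1501.02399.

\bibitem[TTT26]{TTT} R. Takloo-Bighash, S. Tanimoto, and Yu. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem[TT11]{TT} S. Tanimoto and Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}, arXiv:1104.0266.

\bibitem[Wan23]{Wa} V. Y. Wang, \emph{Asymptotic growth of translation-dilation orbits}, arXiv:2309.07626.

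\end{thebibliography}

\end{document}
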